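# Non-polyhedral soap-film cones in dimensions six and seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 6$ we construct a hypercone in $\mathbb R^n$ that is area-minimizing in Almgren's soap-film sense and has curved sheets. Thus soap-film singularities below the Simons dimension $8$ need not be polyhedral. The example in $\mathbb R^6$ is the interface of a perimeter-minimizing partition into eleven chambers. The proof uses no computer calculation.

## 1. Introduction

A closed set $C\subset\mathbb R^n$ of locally finite $\mathcal H^{n-1}$ measure is *Almgren minimal* [Al] if
$$\mathcal H^{n-1}(C\cap \mathbb B)\le \mathcal H^{n-1}(\varphi(C\cap \mathbb B))$$
for every closed ball $\mathbb B$ and every Lipschitz map $\varphi:\mathbb R^n\to\mathbb R^n$ that maps $\mathbb B$ into itself and is the identity outside $\mathbb B$. Almgren-minimal cones model the singularities of soap films and bubble clusters. Describing them for $n>3$ is a long-standing problem; see [SM], [CS, §2] and [Va].

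### Previous results

- Taylor [Ta] proved that the only minimal cones in $\mathbb R^3$ are the plane, the $Y$ cone and the tetrahedral cone.
- Lawlor and Morgan [LM] proved that the cone over the $(n-2)$-skeleton of the regular simplex is minimal. Brakke [Br] proved the same for the cube when $n\ge4$.
- Valfells [Va], and earlier Brakke in unpublished work, classified the polyhedral minimal cones in $\mathbb R^4$. The recent codimension-two examples of [HLZ] are also polyhedral.
- With two chambers, all minimizing cones are flat for $n\le7$ [Si], and curved ones exist for $n\ge8$ [BDG]. The recent minimizing capillary cones of [FTW] also lie in dimension at least $8$.

These results leave a basic question: **is every Almgren-minimal hypercone in dimension less than eight polyhedral?** To my knowledge it was open for each $n=4,5,6,7$. We show that the answer is no.

### The new result

A *partition* $\mathcal E=(E_\alpha)$ is a finite family of sets of locally finite perimeter that partition $\mathbb R^n$ up to null sets. Let $\mu_{\mathcal E}$ be $\mathcal H^{n-1}$ restricted to $\bigcup\partial^*E_\alpha$. We call $\mathcal E$ *$\Lambda$-minimizing in $U$* if
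$$\mu_{\mathcal E}(U')\le\mu_{\mathcal F}(U')+\Lambda\sum_\alpha|E_\alpha\triangle F_\alpha|$$
whenever $U'\Subset U$ is open and $\mathcal F$ agrees with $\mathcal E$ outside a compact subset of $U'$. It is *minimizing* if this holds with $\Lambda=0$ and $U=\mathbb R^n$.

**Theorem.** *Let $n\ge6$. There is a minimizing partition of $\mathbb R^n$ into $n+5$ nonempty open cones*
$$A_0,\dots,A_{n-4},\qquad B_e\quad(e=\pm e_1,\dots,\pm e_4),$$
*such that the complement $C$ of their union has the following properties.*

1. *$C$ is an Almgren-minimal cone, and it does not split off a line.*
2. *Each $\partial A_i\cap\partial B_e$ contains a real-analytic minimal hypersurface, relatively open in $C$, no open piece of which is flat.*

*In particular, there are non-polyhedral Almgren-minimal hypercones in $\mathbb R^6$ and $\mathbb R^7$.*

This lowers the least known dimension from $8$ to $6$. Dimensions $4$ and $5$ are not settled here. We use Euclidean area, with equal weight on all interfaces. For anisotropic area, a curved minimizing cone in $\mathbb R^4$ was found by Morgan [Mo].

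### Method

One step resembles the idea behind Wang's Bernstein theorem for stable Plateau surfaces [Wa]. There, constants attached to the chambers give data that are automatically compatible at the junctions, and the junction terms cancel in the sum over chambers. What remains is a scalar second-variation inequality with no junction term, to which a cutoff argument applies.

We attach constant *vectors* to the chambers, as in the paired calibrations of [LM, Br]. Subtracting their difference from the unit normal of a sheet turns the $120^\circ$ condition into tangency to the mirrors of a reflection group. The second-variation identity then has no junction term (§4). Wang uses such a cancellation to deduce flatness from stability. We use it in the opposite direction, to prove a stability estimate for curved sheets.

The sheets are the level sets of a solution of a resolvent equation, as in Chambolle's scheme [Ch]. The estimate prevents them from jumping over the origin, and our cone is a blow-up of the one that passes through it.

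### Quoted results

Besides standard elliptic theory [GT] and the theory of sets of finite perimeter [Ma], we use the following. For (F1)–(F3), see [Ma, Part IV], [CLM] and [CS, §2].

- **(F1)** An $L^1_{\rm loc}$ limit of $\Lambda$-minimizing partitions in $U$ is $\Lambda$-minimizing in $U$.
- **(F2)** If $\mathcal E$ is $\Lambda$-minimizing near $0$, then along some sequence $r\to0$ the partitions $\mathcal E/r$ converge in $L^1_{\rm loc}$ to a minimizing partition into cones.
- **(F3)** The chambers of a minimizing partition have disjoint open representatives such that $\mu_{\mathcal E}$ is $\mathcal H^{n-1}$ restricted to the complement of their union.
- **(F4)** (Bony [Bo].) Suppose $\phi\in W^{2,s}_{\rm loc}$, $s>n$, has a local maximum at $z_0$, and $\mathsf a(z)$ is a bounded nonnegative matrix. Then $\operatorname{ess\,liminf}_{z\to z_0}\mathsf a:D^2\phi\le0$.

## 2. The vectors attached to the chambers

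Write $n=k+4$ with $k\ge2$, and $z=(x,y)\in\mathbb R^k\times\mathbb R^4$. We regard both factors as subspaces of $\mathbb R^n$, and write $p_x,p_y$ for the projections of a vector $p$.

Let $P_0,\dots,P_k\in\mathbb R^k$ be the vertices of a regular simplex with unit edges, centred at $0$. Thus
$$|P_i|^2=\frac{k}{2(k+1)},\qquad \sum_i(P_i\cdot x)^2=\frac{|x|^2}2.$$
For $e\in\{\pm e_1,\dots,\pm e_4\}\subset\mathbb R^4$ put $Q_e=e/\sqrt2$, and let $Q=Q_{e_1}$. Define
$$S_i=\{x:P_i\cdot x=\max_jP_j\cdot x\},\qquad T_e=\{y:e\cdot y=|y|_\infty\},$$
$$N=Q-P_0,\qquad d=1-|N|^2=\frac1{2(k+1)}.$$
The inequality $d>0$ will force curvature, and the smallness of $d$ will give stability.

Let $\Gamma$ be the reflection group generated by permutations of the $P_i$ and signed permutations of the coordinates of $y$. A fundamental domain is $W=W_1\times W_2$, where
$$W_1=\{P_0\cdot x\ge\dots\ge P_k\cdot x\},\qquad W_2=\{y_1\ge y_2\ge y_3\ge y_4\ge0\}.$$
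Any two vectors of $W_1$ have nonnegative inner product, and likewise for $W_2$.

Let $r_1,\dots,r_n$ be the inner unit normals of the facets of $W$. Put $\epsilon_i=-1$ if $r_i\in\mathbb R^k$, and $\epsilon_i=1$ if $r_i\in\mathbb R^4$. Then
$$\epsilon_i\epsilon_j\,r_i\cdot r_j\le0\quad(i\ne j),\qquad m_i:=\epsilon_i\,r_i\cdot N\ge0.\tag{1}$$
Consider the compact convex set
$$K=\{w:\ -w_x\in W_1,\ w_y\in W_2,\ |N+w|\le1\}.$$

**Lemma 1.** *Let $w\in K$, $\xi=N+w$, $a=-P_0\cdot w_x$ and $(x,y)\in W$. Then*
$$P_0\cdot x\le-x\cdot\xi\le|x|,\qquad \frac{|y|}{\sqrt8}\le Q\cdot y\le y\cdot\xi\le|y|,\qquad N\cdot\xi\ge|N|^2,\tag{2}$$
$$1-|\xi|^2\le d-2a-|w_x|^2,\qquad 0\le a\le \frac d2,\qquad |w_x|^2\le\frac k2\,a.\tag{3}$$

*Proof.* The vectors $x,P_0,-w_x$ lie in $W_1$, the vectors $y,Q,w_y$ lie in $W_2$, and $y_1\ge|y|/2$. This gives everything except the last inequality.

The numbers $a_i=-P_i\cdot w_x$ have sum $0$ and maximum $a$, so they lie in $[-ka,a]$. Expanding $\sum(a-a_i)(a_i+ka)\ge0$ gives
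$$|w_x|^2=2\sum a_i^2\le2k(k+1)a^2.$$
Now use $a\le d/2$. ∎

Opposite vectors $Q_e$ and $Q_{-e}$ are too far apart for a calibration. The next lemma repairs this. It is a closed-form variant of Brakke's construction for the cube [Br], with the additional property (c).

**Lemma 2.** *There are bounded divergence-free fields $V_e$ on $\mathbb R^4$, locally Lipschitz away from $0$, with $V_{\gamma e}(\gamma y)=\gamma V_e(y)$ for all signed permutations $\gamma$, such that:*

*(a) $V_e=Q_e$ on $T_e$;*

*(b) $|V_e-V_{\tilde e}|\le1$ for all $e,\tilde e$;*

*(c) $|V_e(y)+\omega|\le|Q+\omega|$ for $y,\omega\in W_2$.*

*Proof.* For $0\le\theta\le1$ and $\sigma=1-\theta$, set
$$b(\theta)=1-\frac\sigma4-\frac{\sigma^2}{16},\qquad c(\theta)=\frac\sigma4-\frac{\sigma^2}{16}.$$
Put $b=1$ and $c=0$ for $\theta\ge1$. Extend to negative arguments by $c(-\theta)=c(\theta)$ and $b(-\theta)=\frac{11}8-b(\theta)$. These functions are Lipschitz, and
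$$0\le b\le1,\qquad c\ge0,\qquad b'+\theta c'=2c,\qquad b^2+2c+3c^2\le1.\tag{4}$$
Indeed, on $[0,1]$ the last expression equals $1-\sigma^3/16+\sigma^4/64$, and $b(-\theta)\le b(\theta)$ for $\theta\ge0$.

Write $y=(y\cdot e)e+y'$, $\tau=|y'|_\infty$ and $\theta=y\cdot e/\tau$. Define
$$\sqrt2\,V_e(y)=b(\theta)e-c(\theta)\,y'/\tau.$$
This field is locally constant where $|\theta|>1$, so it extends across the axis $y'=0$, $y\neq0$, and (a) holds. The divergence of the right side is $(b'+\theta c'-2c)/\tau=0$. The origin is removable because the field is bounded.

For (b), first note that $\sqrt2\,|V_e-V_{-e}|=11/8<\sqrt2$. If $e\perp\tilde e$, normalize $|y|_\infty=1$ and write $y=\theta e+\tilde\theta\tilde e+y''$, so that $|y''|^2\le2$. Let $b,c$ and $\tilde b,\tilde c$ denote the values at $\theta$ and $\tilde\theta$. By (4),
$$\begin{aligned}2|V_e-V_{\tilde e}|^2&=(b+\theta\tilde c)^2+(\tilde b+\tilde\theta c)^2+(c-\tilde c)^2|y''|^2\\&\le(b^2+2c+3c^2)+(\tilde b^2+2\tilde c+3\tilde c^2)\le2.\end{aligned}$$

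For (c), we have $2|V_e|^2\le b^2+3c^2\le1=2|Q|^2$. Also $y'\cdot\omega\ge0$ and $b\,e\cdot\omega\le\omega_1$, so $V_e\cdot\omega\le Q\cdot\omega$. ∎

## 3. A scalar equation with a gradient constraint

Fix a small $\delta>0$. Define
$$\rho(r)=(\delta^4+r^4)^{1/4},\qquad \Psi(r)=\frac{r^2}{\rho(r)}+\int_r^\infty\frac{\delta^4\sigma}{\rho(\sigma)^5}\,d\sigma,\qquad H(p)=\Psi(|p|)-N\cdot p.$$
Then $\Psi'=r/\rho$. Write $\rho=\rho(|p|)$, $\xi=p/\rho$ and $t=|\xi|<1$. The function $H$ is smooth, with
$$w(p):=DH(p)=\xi-N,\qquad (D^2H)^{-1}=\rho\Big(I+\frac{t^2}{1-t^4}\,\xi\otimes\xi\Big).\tag{5}$$
Since $\rho(|p|)$ is convex in $p$, the set
$$G=\{p:|p|\le1,\ w(p)\in K\}=\{p:|p|\le1,\ \epsilon_i r_i\cdot p\ge m_i\rho(|p|)\text{ for all }i\}$$
is compact and convex.

For small $\delta$ we have $\rho(1)|N|\le1$. Choose $\lambda\ge1$ so that $q=\rho(1)(Q-\lambda P_0)$ is a unit vector. Then $w(q)=-(\lambda-1)P_0$, so
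$$q\in G,\qquad r_i\cdot w(q)\le0\quad\text{for all }i.\tag{6}$$

**Proposition 3.** *There is a function $u$ on $W$, smooth in the interior, with*
$$Du\in G,\qquad f:=u-q\cdot z\le0,\qquad |u|\le C_0+|z|,$$
*where $C_0$ is independent of $\delta$, such that*
$$\int_W w(Du)\cdot D\phi+f\phi=0\qquad\text{for all }\phi\in C_c^\infty(\mathbb R^n).\tag{7}$$

The test functions in (7) need not vanish on $\partial W$. So (7) says that $\operatorname{div}w=f$ and that $w$ is tangent to the mirrors.

*Proof.* **Step 1: a property of $G$.** If $\omega$ is an outer normal to $G$ at $p\in G$, then
$$(r_i\cdot w(p))(r_i\cdot\omega)\ge0\quad\text{for all }i.\tag{8}$$
To see this, we may assume $\epsilon_ir_i\cdot w(p)>0$. Then $\epsilon_ir_i\cdot p>0$, so $p'=p-s\epsilon_ir_i$ has $|p'|<|p|$ for small $s>0$. The $i$-th constraint holds at $p'$ because it is strict at $p$. The other constraints hold by (1). Thus $p'\in G$, which gives $\epsilon_ir_i\cdot\omega\ge0$.

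**Step 2: penalization.** Let $\pi$ be the nearest-point projection onto $G$. Add to $H$ a smooth convex radial function vanishing on the unit ball, so that the sum $\tilde H$ has bounded and uniformly positive Hessian.

Fix a smooth nonincreasing function $\beta_1$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Put $\beta(s)=\ell\beta_1(\ell s)$ for $\ell\ge1$. Consider, on all of $\mathbb R^n$, the equation
$$u-q\cdot z=\operatorname{div}D\tilde H(Du)+\sum_i\beta(r_i\cdot z)\,r_i\cdot w(\pi Du).\tag{9}$$
It is uniformly elliptic, and its last term is a bounded Lipschitz function of $(z,Du)$.

Solve (9) on large balls with boundary values $q\cdot z$ [GT, Ch. 15]. The maximum principle bounds $u-q\cdot z$ independently of the ball. Interior estimates [GT, Chs. 6, 9, 13, 15] then give an entire solution $u\in C^2$ for which $u-q\cdot z$, $Du$ and $D^2u$ are bounded. Moreover $u\in W^{3,s}_{\rm loc}$ for all $s<\infty$.

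In Steps 3 and 4, constants may depend on $\delta$ and $\ell$. We write $\langle z\rangle=(1+|z|^2)^{1/2}$.

**Step 3: $u\le q\cdot z$.** At a maximum point of $u-q\cdot z-\varepsilon\langle z\rangle$ we have $|Du-q|\le\varepsilon$ and $D^2u\le\varepsilon I$. By (6) and (9), $u-q\cdot z\le C\varepsilon$ at that point. Let $\varepsilon\to0$.

**Step 4: $Du\in G$.** Suppose that $d_0=\sup\operatorname{dist}(Du,G)>0$. For small $\varepsilon$, the function $\operatorname{dist}(Du,G)-\varepsilon\langle z\rangle$ has a maximum at a point $z_0$ where the distance is at least $d_0/2$.

Let $\bar p=\pi Du(z_0)$, and let $\omega$ be the unit vector pointing from $\bar p$ to $Du(z_0)$. Put $\psi=\omega\cdot Du$. We have $\omega\cdot(p-\bar p)\le\operatorname{dist}(p,G)$ for all $p$, with equality at $Du(z_0)$. Hence $\psi-\varepsilon\langle z\rangle$ also has a maximum at $z_0$.

Differentiating (9) in the direction $\omega$ gives, almost everywhere,
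$$\psi-\omega\cdot q\le D^2\tilde H(Du):D^2\psi+C|D\psi|+\sum_i\beta'(r_i\cdot z)(r_i\cdot\omega)\,r_i\cdot w(\pi Du).$$
The sum is continuous. It is nonpositive at $z_0$, by (8) and $\beta'\le0$. So (F4) gives $\psi(z_0)-\omega\cdot q\le C\varepsilon$. Since $q\in G$, we have $\omega\cdot q\le\omega\cdot\bar p$. Therefore $d_0/2\le C\varepsilon$, which is false for small $\varepsilon$.

**Step 5: $\ell\to\infty$.** By Step 4 we may drop $\pi$ and the tilde from (9). With the weight
$$\kappa_\ell(z)=\exp\Big(-\sum_i\int_{r_i\cdot z}^\infty\beta\Big),$$
the equation becomes $\operatorname{div}(\kappa_\ell\,w(Du))=\kappa_\ell f$. The weight equals $1$ on $W$ and tends boundedly to $0$ outside $W$.

Test the equation with a fixed nonnegative bump function supported inside $W$. Since $|w|\le2$ and $|Du|\le1$, we get $|u|\le C_0+|z|$ uniformly in $\ell$ and $\delta$. A subsequence therefore converges locally uniformly. By interior estimates it converges smoothly on compact subsets of $\operatorname{int}W$. Dominated convergence gives (7). ∎

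## 4. Second variation without junction terms

We first prove the pointwise inequality behind the stability estimate. Put
$$J(p)=H(p)-w_y\cdot p_y,\qquad\text{where }w=w(p).$$

**Lemma 4.** *Let $p\in G$ and $0\ne y\in W_2$. Set $\Xi=w_x-J\,y/(y\cdot p)$. Then*
$$\Xi\cdot(D^2H)^{-1}\Xi\le2J.$$

*Proof.* Define $\eta\ge0$ by $\Psi(|p|)=\rho(t^2+\eta)$. In the integral defining $\Psi$, substitute $s=\sigma/\rho(\sigma)$. Since $\rho=\delta(1-t^4)^{-1/4}$, this gives
$$\eta=\int_t^1s\Big(\frac{1-t^4}{1-s^4}\Big)^{1/4}ds\le\int_t^1s\Big(\frac{1-t^2}{1-s^2}\Big)^{1/4}ds=\frac23(1-t^2).\tag{10}$$
We have $H=\rho\eta+w\cdot p$. With $a$ as in Lemma 1, it follows that
$$j:=J/\rho=\eta+w_x\cdot\xi=\eta+a+|w_x|^2.$$
By (10) and (3),
$$0\le j\le\frac23d+\frac{|w_x|^2-a}3\le\frac23d+\frac{k-2}{12}\,d=\frac{k+6}{24(k+1)}\le\frac19.$$
Now $\Xi=w_x-jy/(y\cdot\xi)$, so $\Xi\cdot\xi=-\eta$. Using (5), (2) and (10), we get
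$$\frac{\Xi\cdot(D^2H)^{-1}\Xi}{\rho}=|w_x|^2+\frac{j^2|y|^2}{(y\cdot\xi)^2}+\frac{t^2\eta^2}{1-t^4}\le|w_x|^2+8j^2+\frac\eta3\le j+\frac89j\le 2j.\qquad∎$$

**Proposition 5.** *The function of Proposition 3 satisfies*
$$\int_W\frac{e^{-|z|}}{\rho(|Du|)}\le10\int_We^{-|z|}.\tag{11}$$

*Proof.* A dot denotes the derivative $y\cdot D$. Its flow consists of the maps $L_s(x,y)=(x,sy)$, $s>0$, which preserve $W$. Write $p=Du$, $w=w(p)$ and $v=\dot u=y\cdot p$. By (2),
$$\delta|y|/\sqrt8\le v\le\rho|y|.\tag{12}$$

**Step 1: differentiating up to the boundary.** The function $u_s=u\circ L_s$ satisfies (7) with flux $L_s^{-1}w(L_s^{-1}Du_s)$ and source $f\circ L_s$. Hence, for Lipschitz $\phi$ supported in a fixed ball and $s$ near $1$,
$$\Big|\int_W(w(Du_s)-w(Du))\cdot D\phi\Big|\le C|s-1|\int_W(|D\phi|+|\phi|).$$
On that ball, $|u_s-u|\le C|s-1|$. The map $w(\cdot)$ is Lipschitz and strongly monotone on bounded sets. Taking $\phi=\zeta^2(u_s-u)$ with $\zeta\in C_c^\infty(\mathbb R^n)$ therefore yields
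$$\int_W\zeta^2|D(u_s-u)|^2\le C_{\delta,\zeta}|s-1|^2.$$
Thus $Dv$, $\dot p$ and $\dot w$ are square integrable on bounded subsets of $W$.

Apply (7) to $\dot\phi$ and integrate by parts along the rays $s\mapsto(x,sy)$. This gives
$$\int_W(\dot w-w_y)\cdot D\phi+\dot f\phi=0.$$
Adding (7), we obtain
$$\int_W(\dot w+w_x)\cdot D\phi+(\dot f+f)\phi=0.\tag{13}$$
By density, (13) holds for every $\phi\in H^1(W)$ of bounded support.

**Step 2: a pointwise identity.** In the interior of $W$, define
$$Z=\frac{Jy}{v^2}-\frac{\dot w+w_x}{v}=-\frac{\dot w+\Xi}{v}.$$
We have
$$Dv=\dot p+p_y,\qquad\dot v=v+y\cdot\dot p,\qquad\dot J=w_x\cdot\dot p-\dot w\cdot p_y,\qquad\operatorname{div}y=4.$$
Together with (13), these give
$$\operatorname{div}\frac{Jy}{v^2}=\frac{2J+w_x\cdot\dot p-\dot w\cdot p_y-2J\,y\cdot\dot p/v}{v^2},$$
$$-\operatorname{div}\frac{\dot w+w_x}{v}=\frac{\dot w\cdot\dot p+\dot w\cdot p_y+w_x\cdot\dot p}{v^2}-\frac{\dot f+f}v.$$
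The two numerators over $v^2$ add up to $\dot w\cdot\dot p+2\Xi\cdot\dot p+2J$. Since $\dot w=D^2H\,\dot p$, completing the square yields
$$\operatorname{div}Z=Z\cdot(D^2H)^{-1}Z+\frac{2J-\Xi\cdot(D^2H)^{-1}\Xi}{v^2}-\frac{\dot f+f}{v}.$$
Here $f\le0$, $\dot f=v-q\cdot y$, and $q\cdot y\ge Q\cdot y\ge|y|/\sqrt8$. By (5), Lemma 4 and (12),
$$\operatorname{div}Z\ge\rho|Z|^2+\frac1{\sqrt8\,\rho}-1.\tag{14}$$

**Step 3: integration.** Let $\chi$ be Lipschitz with compact support in $\mathbb R^n\setminus\{y=0\}$. Then
$$\int_W\chi^2\operatorname{div}Z=-2\int_W\chi\,Z\cdot D\chi,$$
with no term from $\partial W$. For the part $Jy/v^2$, this follows by integration along the rays. For the other part, it is (13) with $\phi=\chi^2/v$. All the integrals converge, by Step 1 and (12).

Combining this identity with (14) and Young's inequality gives
$$\frac1{\sqrt8}\int_W\frac{\chi^2}\rho\le\int_W\chi^2+\int_W\frac{|D\chi|^2}\rho.$$
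The set $\{y=0\}$ has codimension four, so such functions $\chi$ are dense in $H^1(\mathbb R^n)$. Since $\rho\ge\delta$, we may take $\chi=e^{-|z|/2}$. Then (11) follows from $1/\sqrt8-1/4>1/10$. ∎

## 5. A calibrated family of partitions

**Proposition 6.** *There are $\Gamma$-invariant Lipschitz functions $u,f$ on $\mathbb R^n$ and a bounded $\Gamma$-equivariant field $w$ such that $\operatorname{div}w=f$ in distributions and, almost everywhere in $W$,*
$$w\in K,\qquad Du\ne0,\qquad N+w=\frac{Du}{|Du|}.\tag{15}$$
*In particular, every level set of $u$ is Lebesgue null.*

*Proof.* Denote the objects of Proposition 3 by $u_\delta,f_\delta,w_\delta$. Along a sequence $\delta\to0$, we have $u_\delta\to u$ and $f_\delta\to f$ locally uniformly on $W$. We may also assume $Du_\delta\to Du$ and $w_\delta\to w$ weakly-$*$ in $L^\infty$. Then $w\in K$ by convexity, and (7) holds for the pair $w,f$.

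By (2), $N\cdot Du_\delta\ge|N|^2\rho(|Du_\delta|)$. So (11) and the convexity of $s\mapsto1/s$ give
$$\int_W\frac{e^{-|z|}}{N\cdot Du}\le\liminf_{\delta\to0}\int_W\frac{e^{-|z|}}{N\cdot Du_\delta}<\infty.$$
Hence $Du\ne0$ almost everywhere.

Let $0\le\zeta\in C_c^\infty(\mathbb R^n)$. Testing (7) with $\zeta u_\delta$, and its limit with $\zeta u$, shows that
$$\int_W\zeta\,w_\delta\cdot Du_\delta\to\int_W\zeta\,w\cdot Du.$$
Moreover $(N+w_\delta)\cdot Du_\delta=|Du_\delta|^2/\rho\ge|Du_\delta|-\delta$. By lower semicontinuity,
$$\int_W\zeta\,(N+w)\cdot Du\ge\int_W\zeta|Du|.$$
Since $|N+w|\le1$, this proves (15).

Finally, extend $u,f,w$ by reflection. Summing (7) over the images of $W$ gives $\operatorname{div}w=f$ on $\mathbb R^n$. ∎

For $s\in\mathbb R$, let $\mathcal E^s$ have the chambers
$$A_i^s=\{u<s\}\cap(S_i\times\mathbb R^4),\qquad B_e^s=\{u>s\}\cap(\mathbb R^k\times T_e).$$

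**Proposition 7.** *For every $s$ and every open ball $U$, the partition $\mathcal E^s$ is $\Lambda$-minimizing in $U$, with $\Lambda=\sup_U|f|$.*

*Proof.* Attach to the chambers the fields
$$X_{A_i}=P_i-w,\qquad X_{B_e}=V_e(y).$$
We claim that $|X_\alpha-X_\beta|\le1$ almost everywhere, for all pairs of labels. For two $A$ labels this is clear, and for two $B$ labels it is Lemma 2(b). For a mixed pair, by equivariance it suffices to work in $W$. There $-w_x\in W_1$ and Lemma 2(c) give
$$|X_{B_e}-X_{A_i}|^2=|w_x-P_i|^2+|V_e+w_y|^2\le|w_x-P_0|^2+|Q+w_y|^2=1.$$

Fix $0\le\zeta\in C_c^\infty(\mathbb R^n)$ with $\zeta=1$ on $U$. For a partition $\mathcal F$ with the same labels, put
$$I(\mathcal F)=-\sum_\alpha\int_{F_\alpha}\operatorname{div}(\zeta X_\alpha).$$
For smooth fields, the divergence theorem rewrites this as
$$\sum_{\alpha<\beta}\int_{\partial^*F_\alpha\cap\partial^*F_\beta}\zeta\,(X_\beta-X_\alpha)\cdot\nu_\alpha\,d\mathcal H^{n-1},\tag{16}$$
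where $\nu_\alpha$ is the outer normal of $F_\alpha$. Mollification preserves the bounds $|X_\alpha-X_\beta|\le1$. Therefore $I(\mathcal F)\le\int\zeta\,d\mu_{\mathcal F}$ for every $\mathcal F$.

We next show that equality holds for $\mathcal F=\mathcal E^s$, for almost every $s$. By the coarea formula, the following hold for almost every $s$:

- The set $\{u<s\}$ has locally finite perimeter. Up to $\mathcal H^{n-1}$-null sets, its reduced boundary is $\{u=s\}$, with outer normal $\nu=Du/|Du|$.
- The level set meets the mirrors, and the set where the reflected form of (15) fails, in an $\mathcal H^{n-1}$-null set.
- We have $\int_{\{u<s\}}\operatorname{div}(\zeta w)=\int_{\{u=s\}}\zeta\,w\cdot\nu\,d\mathcal H^{n-1}$. To see this, integrate $\Phi(u)\operatorname{div}(\zeta w)$ by parts for arbitrary $\Phi\in C^1(\mathbb R)$.

The remaining fields $P_i$ and $V_e$ are continuous off the $\mathcal H^{n-1}$-null set $\{y=0\}$. So (16) is valid for these partitions $\mathcal E^s$, with $w$ cancelling on the interfaces between two $A$ chambers.

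On each interface, $X_\beta-X_\alpha$ equals the unit normal $\nu_\alpha$. It is $P_j-P_i$ between $A_i^s$ and $A_j^s$. It is $Q_{\tilde e}-Q_e$ between $B_e^s$ and $B_{\tilde e}^s$, where necessarily $e\perp\tilde e$. It is $Du/|Du|$ between $A_i^s$ and $B_e^s$, by (15). Hence $I(\mathcal E^s)=\int\zeta\,d\mu_{\mathcal E^s}$.

Now suppose $\mathcal F$ agrees with such an $\mathcal E^s$ outside a compact subset of $U'\Subset U$. Since $\operatorname{div}X_\alpha$ is $-f$ or $0$,
$$\mu_{\mathcal E^s}(U')-\mu_{\mathcal F}(U')\le I(\mathcal E^s)-I(\mathcal F)\le\Lambda\sum_\alpha|E_\alpha^s\triangle F_\alpha|.$$
This proves the proposition for almost every $s$.

Every level set of $u$ is null, so $s\mapsto\mathcal E^s$ is continuous in $L^1_{\rm loc}$. By (F1), the proposition holds for every $s$. ∎

## 6. Proof of the Theorem

Apply (F2) to $\mathcal E^{u(0)}$ at the origin. We obtain a $\Gamma$-symmetric minimizing partition into cones
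$$A_i\subset S_i\times\mathbb R^4,\qquad B_e\subset\mathbb R^k\times T_e.$$
Take the open representatives given by (F3), and let $C$ be the complement of their union.

Let $S=S_0\times T_{e_1}$. This convex cone is the union of the sets $\gamma W$ with $\gamma N=N$. Hence (2) holds almost everywhere in $S$ for $\xi=Du/|Du|$. Only $A_0$ and $B_{e_1}$ can meet the interior of $S$.

### All chambers survive the blow-up

By (2), almost everywhere in $S$,
$$(Q\cdot y-|x|)\,|Du|\le z\cdot Du\le(|y|-P_0\cdot x)\,|Du|.$$
Integrate along rays from the origin and pass to the blow-up. Up to null sets, this gives
$$S\cap\{Q\cdot y>|x|\}\subset B_{e_1},\qquad S\cap\{P_0\cdot x>|y|\}\subset A_0.\tag{17}$$
By symmetry, all $n+5$ chambers are nonempty.

If $C$ split off a line, every chamber would contain a line in that direction. Neither $S_0$ nor $T_{e_1}$ contains a line, so this is impossible.

### The sheet in $S$ is analytic and connected

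Let $M=C\cap\operatorname{int}S$. For a unit vector $\omega$, (2) gives $\omega\cdot Du\ge0$ on the open cone
$$\big\{z\in\operatorname{int}S:\ \big|\omega-y/|y|\big|<1/\sqrt8\big\}.$$
This monotonicity passes to the indicator of $\{u>u(0)\}$, and then to its blow-up. Thus, near each of its points $(x,y)$, the set $M$ is a Lipschitz graph in the direction $y$, with $A_0$ below and $B_{e_1}$ above. The graph minimizes area locally, so it is a real-analytic minimal hypersurface.

By (17), each ray $s\mapsto(x,sy)$ in $\operatorname{int}S$ starts in $A_0$ and ends in $B_{e_1}$. Every crossing of $M$ goes from $A_0$ to $B_{e_1}$. So there is exactly one crossing, and it depends continuously on the ray. Hence $M$ is nonempty and connected.

### The sheet is curved

Suppose an open piece of $M$ is flat. By analyticity and connectedness, the cone $M$ lies in a hyperplane through $0$. It is open and closed in the intersection of that hyperplane with $\operatorname{int}S$. Therefore, for some unit vector $\nu$,
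$$M=\nu^\perp\cap\operatorname{int}S,\qquad B_{e_1}\cap\operatorname{int}S=\{\nu\cdot z>0\}\cap\operatorname{int}S.$$

Because $k\ge2$, every facet of $S$ meets both regions in (17) in nonempty relatively open sets. The function $\nu\cdot z$ does not vanish identically on a facet, since $\nu^\perp$ meets $\operatorname{int}S$. So $\nu^\perp$ crosses the relative interior of every facet.

Let $r$ be the inner unit normal of a facet. Near a crossing point, $C$ consists of three half-hyperplanes: $M$, its mirror image, and half of the mirror. The mirror image has normal $\nu'=\nu-2(\nu\cdot r)r$. By stationarity the three meet at $120^\circ$, so their cyclically oriented unit normals sum to zero. There are two cases.

- If $r=Q-Q_e$ with $e\perp e_1$, the chambers are $A_0,B_{e_1},B_e$. Balancing gives $\nu-\nu'=r$, so $\nu\cdot r=\frac12=N\cdot r$.
- If $r=P_0-P_j$, the chambers are $A_0,A_j,B_{e_1}$. Balancing gives $\nu'-\nu=r$, so $\nu\cdot r=-\frac12=N\cdot r$.

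These normals $r$ span $\mathbb R^n$, so $\nu=N$. This contradicts $|N|^2=1-d<1$. Assertion 2 follows by symmetry.

### Almgren minimality

Let $\varphi$ and $\mathbb B$ be as in the definition, and denote the open chambers by $E_\alpha$. The map $\varphi$ is proper and has degree one. On the complement of the closed null set $\varphi(C)$, the degrees $\deg(\varphi,E_\alpha,z)$ are locally constant and sum to one.

Order the labels, and assign each $z\notin\varphi(C)$ to the first label with nonzero degree. This produces open sets $F_\alpha$ that agree with $E_\alpha$ outside $\mathbb B$ and satisfy $\partial F_\alpha\subset\varphi(C)$. They have locally finite perimeter, because $\varphi(C)$ has locally finite $\mathcal H^{n-1}$ measure.

For an open ball $U\supset\mathbb B$, minimality and (F3) give
$$\mathcal H^{n-1}(C\cap U)\le\mu_{\mathcal F}(U)\le\mathcal H^{n-1}(\varphi(C)\cap U).$$
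Subtracting $\mathcal H^{n-1}(C\cap U\setminus\mathbb B)$ from both sides shows that $C$ is Almgren minimal. This completes the proof. ∎

## References

[Al] F. J. Almgren, *Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints*, Mem. Amer. Math. Soc. 165 (1976).

[BDG] E. Bombieri, E. De Giorgi, E. Giusti, *Minimal cones and the Bernstein problem*, Invent. Math. 7 (1969).

[Bo] J.-M. Bony, *Principe du maximum dans les espaces de Sobolev*, C. R. Acad. Sci. Paris 265 (1967).

[Br] K. Brakke, *Minimal cones on hypercubes*, J. Geom. Anal. 1 (1991).

[Ch] A. Chambolle, *An algorithm for mean curvature motion*, Interfaces Free Bound. 6 (2004).

[CLM] M. Cicalese, G. P. Leonardi, F. Maggi, *Improved convergence theorems for bubble clusters I*, Indiana Univ. Math. J. 65 (2016); arXiv:1409.6652.

[CS] M. Colombo, L. Spolaor, *Quantitative estimate on singularities in isoperimetric clusters*, arXiv:1609.08597.

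[FTW] B. Firester, R. Tsiamis, Y. Wang, *Area-minimizing capillary cones*, arXiv:2601.18794.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[HLZ] S. Huang, X. Liang, Z. Zhang, *Almgren minimality of products of simplex-skeleton cones*, arXiv:2610.27845.

[LM] G. Lawlor, F. Morgan, *Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms*, Pacific J. Math. 166 (1994).

[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge Univ. Press, 2012.

[Mo] F. Morgan, *The cone over the Clifford torus in $\mathbb R^4$ is $\Phi$-minimizing*, Math. Ann. 289 (1991).

[Si] J. Simons, *Minimal varieties in Riemannian manifolds*, Ann. of Math. 88 (1968).

[SM] J. M. Sullivan, F. Morgan, *Open problems in soap bubble geometry*, Internat. J. Math. 7 (1996).

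[Ta] J. E. Taylor, *The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces*, Ann. of Math. 103 (1976).

[Va] Á. Valfells, *Minimal piecewise linear cones in $\mathbb R^4$*, Math. Scand., doi:10.7146/math.scand.a-140336; arXiv:2208.13718.

[Wa] G. Wang, *Generalized Bernstein theorem for stable minimal Plateau surfaces*, arXiv:2210.11500.
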